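# Graphs with Few Crossings per Edge Have Bounded Book Thickness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how many pages a book needs in order to remove all crossings from a drawing. We show that every graph that can be drawn in the plane with at most $k$ crossings per edge has a book embedding with $O(k\log k)$ pages. To our knowledge, a bound independent of the number of vertices was previously known only for $k\le 1$. We extend the result to drawings on any fixed surface, and to graphs whose edges can be routed along short paths, with low congestion, in a graph that excludes a fixed minor. The proofs use an explicit vertex order built from a breadth-first search tree.

## 1 Introduction

In a *book embedding* of a graph, the vertices are arranged along a line, the *spine*. The edges are distributed among half-planes attached to the spine, the *pages*, so that edges sharing a page do not cross. The fewest pages that suffice is the *book thickness*, or *stack number*, of the graph [6]. Pages and crossings can be traded for each other. Bannister and Eppstein [2] studied one end of this tradeoff, in which there are only one or two pages and the crossings are to be minimized. At the other end, we are given a drawing with crossings and ask how many pages it takes to eliminate them.

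Every planar graph can be embedded in four pages [23], and some planar graphs need four [5, 24]. A graph is *$k$-planar* if it has a drawing in the plane in which each edge is crossed at most $k$ times. It has repeatedly been asked whether, for each $k$, these graphs also have bounded book thickness; see [4, 12, 21]. Three natural approaches to this question fail.

- A $k$-planar graph is a union of $k+1$ planar graphs, but their book embeddings may need different spine orders.
- Replacing crossings by vertices makes the graph planar, but undoing even a bounded number of subdivisions per edge can increase book thickness without bound [11].
- Every $k$-planar graph is a subgraph of the strong product of a path and a graph of bounded treewidth [14], but already the strong products of paths and trees have unbounded book thickness [19].

### 1.1 New results

We answer the question positively: every $k$-planar graph has book thickness $O(k\log k)$ (Theorem 1). Complete graphs show that $\Omega(\sqrt k)$ pages can be necessary. For drawings on a surface of Euler genus $g\ge1$ we obtain $O(gk\log(gk))$ pages (Theorem 2).

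The proof uses only that each edge follows a short path in the planarization of the drawing, and that few of these paths pass through any one vertex. We show that these conditions bound the book thickness even when the planarization is replaced by any graph excluding a fixed minor (Theorem 3). For example, any fixed power of a bounded-degree graph excluding a fixed minor has bounded book thickness.

Our spine order divides the levels of a breadth-first search into bands and lists consecutive bands in opposite directions. This outline is familiar from the planar constructions of Heath [17] and Yannakakis [23]. The new ingredient is the rule for placing a vertex, which depends on the deepest region reached by any of its edges. With this rule, each edge of the graph has a set of $O(k)$ nearby vertices of the planarization that accounts for its conflicts along the spine.

### 1.2 Related work

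Bekos, Bruckdorfer, Kaufmann and Raftopoulou [3] proved that $1$-planar graphs have bounded book thickness, and the bound was improved in [1, 8]. Constant bounds are also known for drawings whose crossings are confined to small faces of an uncrossed biconnected spanning subgraph, which include the optimal $2$-planar graphs [4]. For general $k$-planar graphs with fixed $k\ge2$, the best earlier bound that we know of is $O(\log n)$, due to Dujmović and Frati [12]. Their bound holds on every fixed surface.

For graphs drawn without crossings on a surface, Heath and Istrail [18] obtained $O(g)$ pages and Malitz [20] obtained $O(\sqrt g)$. Blankenship [7] used the graph minor structure theorem to bound the book thickness of every proper minor-closed class. Theorem 3 contains her result, and its proof follows the same plan of treating surfaces, vortices and clique-sums in turn. Our description of edges by short paths of low congestion is that of the *shortcut systems* of Dujmović, Morin and Wood [14].

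We have not tried to optimize constant factors. For $k=1$ the earlier bounds are much better than ours.

## 2 Preliminaries

### 2.1 Twists vs pages

All graphs are finite and simple. In a linear order, two disjoint pairs *interleave* if their elements alternate. Two edges can share a page exactly when their pairs of ends do not interleave along the spine. A *twist* is a set of pairwise interleaving edges. Its edges $a_ib_i$ can be numbered so that the ends appear in the order $a_1,\dots,a_t,b_1,\dots,b_t$. In particular, every twist is a matching.

For a fixed order, the interleaving relation on the edges defines a circle graph. Its cliques are the twists and its proper colorings are the valid page assignments. So it is enough to find an order without large twists.

**Lemma 1 (Davies [9]).** *A circle graph with clique number at most $t$, where $t\ge2$, has chromatic number $O(t\log t)$. Hence a graph with a vertex order in which every twist has at most $t$ edges has book thickness $O(t\log t)$.*

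### 2.2 Shortcut graphs

Let $\ell\ge1$ and $d\ge0$ be integers. We call $G$ an *$(\ell,d)$-shortcut graph over* a graph $P$ if $V(G)\subseteq V(P)$ and each edge $e$ of $G$ has a *route* $Q_e$, a path in $P$ between the ends of $e$, such that:

- every route has at most $\ell$ edges;
- every vertex of $P$ is an internal vertex of at most $d$ routes.

Any number of routes may end at one vertex. However, among the routes of a matching, at most $d+1$ contain any given vertex.

As usual, edges in a drawing are simple curves, no edge passes through a vertex, and no three edges cross at one point. Replacing each crossing by a vertex gives the following observation from [14].

**Lemma 2.** *A graph drawn on a surface with at most $k$ crossings per edge is a $(k+1,2)$-shortcut graph over a graph embedded in that surface.*

### 2.3 Plane trees

Let $T$ be a rooted spanning tree of a plane graph. Walk around $T$, starting at the root, and list each vertex when it is first met. We call this order the *preorder* and denote it by $<$. A vertex counts as its own ancestor and descendant. The descendants of a vertex form an interval of the preorder. We call a vertex set connected if it induces a connected subgraph.

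**Lemma 3.** *Let $A$ and $B$ be disjoint connected vertex sets, with $a,a'\in A$ and $b,b'\in B$. Suppose that $A$ contains no ancestor of $b$ or $b'$, and $B$ contains no ancestor of $a$ or $a'$. Then $\{a,a'\}$ and $\{b,b'\}$ do not interleave in the preorder.*

*Proof.* Suppose that they do. Replace $a$ by its ancestor in $A$ closest to the root. The descendants of this ancestor form an interval containing neither $b$ nor $b'$, so the pairs still interleave. Make the corresponding replacements for $a'$, $b$ and $b'$.

The paths of $T$ from the root to these four vertices now form a tree that meets $A\cup B$ only in these vertices, and all four are leaves. They alternate between $A$ and $B$ around the tree. The complement of the tree in the sphere is a disk. A path in $A$ from $a$ to $a'$ and a path in $B$ from $b$ to $b'$ are disjoint curves across this disk with alternating ends, contradicting the Jordan curve theorem. ∎

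## 3 Drawings in the plane

Throughout this section, $G$ is an $(\ell,d)$-shortcut graph over a plane graph $P$. By adding edges we may assume that $P$ is connected.

The idea is to cut $P$ into bands and list each band in preorder, reversing every second band. Parallel edges running straight from one band into the next then become nested. The difficulty comes from long, narrow parts of the inner band. The two shores of such a part can already run in opposite directions in the preorder, and then the reversal turns edges passing across it into a twist. We avoid this by moving both ends of such an edge into the inner band.

### 3.1 Cores, gates and fences

Choose any root, and let $T$ be a breadth-first search tree of $P$. The *level* $\lambda(v)$ of a vertex is its distance from the root. For $j\ge0$, a *core of generation $j$* is a component of the subgraph induced by the vertices of level at least $3\ell j$. The only core of generation $0$ is $P$. Every other core lies in one core of the preceding generation, its *parent*, so the cores form a rooted tree. Since levels change by at most one along an edge,

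$$\text{the parent of a core $C$ contains every vertex within distance $3\ell$ of $C$.}\tag{1}$$

Let $C$ have generation $j\ge1$. Each edge leaving $C$ joins a vertex $y\in C$ of level $3\ell j$ to a vertex $x$ of level $3\ell j-1$. Subdivide this edge by a new vertex, called a *gate of $C$*. Make the gate a child of $x$ in $T$, and if $xy$ was in $T$, make $y$ a child of the gate. Do this for every core, and subdivide the routes accordingly. From now on, each core includes all gates adjacent to its original vertices. Levels and distances continue to refer to the original vertices and edges.

We will use the following immediate properties.

- Cores of the same generation are disjoint.
- A gate of $C$ has exactly one neighbor in $C$. The only edges leaving $C$ join its gates to their parents in $T$.
- A core contains all descendants in $T$ of its vertices. Equivalently, it contains no ancestor of a vertex outside it.

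Let $<$ be the preorder of the enlarged tree $T$. For a core $C\ne P$, let $\alpha(C)$ and $\omega(C)$ be its first and last gates. The *fence* of $C$ is the set of ancestors of these two gates. Of two cores in the same generation, the one with the smaller first gate is *earlier*.

**Lemma 4.** *Let $C\ne P$ be a core. Let $Y$ be a connected set that is disjoint from $C$ and from its fence, and that contains a neighbor of $C$. Then $\alpha(C)<y<\omega(C)$ for every $y\in Y$.*

*Proof.* The set $Y$ contains the parent of a gate $c$ of $C$. Since $Y$ avoids the fence, $\alpha(C)<c<\omega(C)$. The sets $A=C\setminus\{c\}$ and $B=Y\cup\{c\}$ are disjoint and connected. All ancestors of $y$, and all proper ancestors of gates of $C$, lie outside $C$. Thus $A$ contains no ancestor of $c$ or $y$, and $B$ contains no ancestor of $\alpha(C)$ or $\omega(C)$. By Lemma 3, the pair $\{c,y\}$ does not interleave with $\{\alpha(C),\omega(C)\}$. ∎

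### 3.2 The spine order

A vertex $v$ of $G$ *touches* a core $C$ if $v\in C$, or if the route of some edge at $v$ meets $C$. Among the cores that $v$ touches, take those of greatest generation, and call the earliest of them the *owner* of $v$. If the owner has generation $j$, then

$$3\ell j-\ell\le\lambda(v)<3\ell(j+1).\tag{2}$$

We define a sequence of vertices, the *block* of a core $K$, recursively. The *items* of $K$ are the vertices that it owns and its child cores. A vertex is its own *position*, and the position of a child $C$ is $\alpha(C)$. Sort the items by position, in increasing order if $K$ has even generation and in decreasing order otherwise. Then replace each child by its block.

The spine order is the block of $P$. Each block is an interval of this order, consisting of the vertices owned by one core and its descendants.

**Lemma 5.** *The owners of the two ends of an edge of $G$ are equal, are siblings, or are a parent and its child.*

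*Proof.* Let $uv$ be the edge. Assume that the owner $C$ of $v$ has generation $j$ and that the owner of $u$ has generation at most $j$. If $j=0$, both owners are $P$. Otherwise, let $K$ be the parent of $C$. Since $v$ is within distance $\ell$ of $C$, every route of an edge at $u$ stays within distance $3\ell$ of $C$. By (1), all these routes lie in $K$. So $u$ touches $K$, it touches no other core of generation $j-1$, and each core of generation $j$ that it touches is a child of $K$. ∎

The *home* of an edge is the lowest common ancestor of the owners of its ends. By Lemma 5, each end is owned by the home or by one of its children.

**Lemma 6.** *The edges of a twist have at most two different homes.*

*Proof.* Suppose that $e$ and $f$ interleave and have different homes. An end of $e$ lies between the ends of $f$, and therefore in the block of the home of $f$. The two blocks thus intersect, so one home is a descendant of the other. By symmetry, assume that the home of $f$ is the descendant. Its block contains an end of $e$, which is owned by the home of $e$ or by a child of that home. Hence the home of $f$ is a child of the home of $e$. No three cores are pairwise related as parent and child. ∎

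### 3.3 Edges with a common home

Fix a core $K$, and consider the edges whose home is $K$. In this subsection, a *child* means a child of $K$. For an end $v$ of one of these edges, let $p(v)$ be the position of its item. That is, $p(v)=v$ if $K$ owns $v$, and $p(v)=\alpha(C)$ if a child $C$ owns $v$.

Suppose that $v$ is owned by a child $C$ but does not lie in $C$. Choose an edge at $v$ whose route meets $C$. The *lead* of $v$ is the part of this route that starts at $v$ and stops just before it first enters $C$. Other vertices have no lead. For an edge $e$ with home $K$, define two sets of vertices of $P$.

- The *body* $B_e$ consists of $Q_e$ and the leads of the ends of $e$.
- The *guard set* $\Gamma_e$ consists of $B_e$, the ancestors of the ends of $e$, and the fences of the children that own ends of $e$.

The body is connected, and it meets or is adjacent to each child that owns an end of $e$. Call $e$ and $f$ *independent* if $\Gamma_e\cap B_f=\Gamma_f\cap B_e=\emptyset$.

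**Lemma 7.** *Let $e$ and $f$ be independent, and let a child $C$ own an end of $e$. Then:*

1. *$B_f$ is disjoint from $C$;*
2. *if $C$ owns one end of $f$, then no earlier child owns the other.*

*Proof.* Suppose first that $B_f$ meets $C$. We claim that some end $w$ of $f$ touches $C$ without being owned by $C$. If $Q_f$ meets $C$, then both ends touch $C$, and $C$ cannot own both because the home of $f$ is $K$. Otherwise the lead of an end $w$ meets $C$. Then $w$ touches $C$, and $C$ is not its owner because a lead avoids the owner. This proves the claim. The owner of $w$ is $K$ or a child, so by the ownership rule it is a child earlier than $C$.

Consequently, if either statement fails, then $B_f$ meets or is adjacent to $C$, and an end of $f$ is owned by a child $C_0$ earlier than $C$. The set $B_f\cup C_0$ is connected. So the component $Y$ of $(B_f\cup C_0)\setminus C$ that contains $C_0$ is adjacent to $C$.

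The fence of $C$ avoids $B_f$ by independence. It avoids $C_0$ because $C_0$ contains no ancestor of a vertex outside it. Lemma 4, applied to $Y$, now gives $\alpha(C)<\alpha(C_0)$, a contradiction. ∎

**Lemma 8.** *Independent edges do not interleave in the spine order.*

*Proof.* Let $e$ and $f$ be independent. Their bodies are disjoint, so their four ends are distinct. In each application of Lemmas 3 and 4 below, the conditions on ancestors follow from two facts.

- If $v$ is an end of $e$, then the ancestors of $v$ and of $p(v)$ lie in $\Gamma_e$, as does the fence of a child owning $v$. So these vertices avoid $B_f$. The same holds with $e$ and $f$ exchanged.
- A core contains no ancestor of a vertex outside it.

*Case 1: no child owns ends of both edges.* Let $X_e$ be the union of $B_e$ and the children that own ends of $e$, and define $X_f$ in the same way. These sets are connected, and they are disjoint by Lemma 7(1). Each contains the positions $p(v)$ of the two ends of its edge. By Lemma 3, the two pairs of positions do not interleave. The four ends belong to four different items of $K$, so the edges do not interleave either.

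*Case 2: a child $C$ owns ends of both edges.* There is only one such child. If there were two, applying Lemma 7(2) to the later one would give a contradiction. Write $e=ab$ and $f=a'b'$, where $C$ owns $b$ and $b'$. Then $a$ and $a'$ belong to different items of $K$, neither of which is $C$.

Let $Y_e$ be $B_e$ together with the child that owns $a$, if there is one, and define $Y_f$ from $a'$ in the same way. By Lemma 7(1), the connected sets $Y_e$, $Y_f$ and $C$ are pairwise disjoint. Both $Y_e$ and $Y_f$ are adjacent to $C$. Both avoid the fence of $C$, which lies in $\Gamma_e\cap\Gamma_f$. By Lemma 4,

$$\alpha(C)<b,\quad \alpha(C)<p(a),\quad \alpha(C)<b',\quad \alpha(C)<p(a').\tag{3}$$

Apply Lemma 3 to the sets $Y_e$ and $Y_f\cup C$. It shows that $\{b,p(a)\}$ interleaves with neither $\{\alpha(C),b'\}$ nor $\{\alpha(C),p(a')\}$. By (3), this means that neither $b'$ nor $p(a')$ lies between $b$ and $p(a)$. Symmetrically, neither $b$ nor $p(a)$ lies between $b'$ and $p(a')$. The two pairs therefore span disjoint intervals of the preorder. Exchanging $e$ and $f$ if necessary, we have $b<b'$ and $p(a)<p(a')$.

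Suppose that $K$ has even generation. By (3), the block of $C$ precedes both $a$ and $a'$. The items of $C$ are sorted in decreasing order. So the four ends appear on the spine as $b',b,a,a'$, and the edges are nested. If $K$ has odd generation, the four ends appear in the reverse order and the edges are again nested. ∎

### 3.4 Counting

**Lemma 9.** *Every twist in the spine order has at most $156\,\ell(2d+1)$ edges.*

*Proof.* By Lemma 6, it suffices to show that a twist $M$ whose edges have one home $K$ has at most $78\,\ell(2d+1)$ edges. Let $K$ have generation $j$. A body or guard set that contains a gate also contains its parent in $T$. So, when looking for intersections of these sets, we need only consider original vertices.

An original vertex $x$ lies in the bodies of at most $2d+1$ edges of $M$. Indeed, it is an end of at most one edge of $M$. If it lies in the body of any other $f\in M$, then it is an internal vertex of the route of an edge $h$ that equals $f$ or shares an end with $f$. There are at most $d$ choices for $h$, and each gives at most two choices for $f$ because $M$ is a matching.

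By (2), the ends of edges of $M$ have levels at least $3\ell j-\ell$ and less than $3\ell(j+2)$. So all their bodies lie at levels at least $3\ell j-2\ell$. At these levels, a guard set $\Gamma_e$ contains at most

- $3\ell$ original vertices of $B_e$,
- $8\ell$ original ancestors of each of the two ends of $e$, and
- $5\ell$ original ancestors of each of the at most four gates that define its fences.

The total is at most $39\ell$. Thus $\Gamma_e$ meets the bodies of at most $N=39\ell(2d+1)$ edges of $M$, including $e$ itself. By Lemma 8, no two edges of $M$ are independent. Therefore $\binom{|M|}{2}\le |M|(N-1)$, and $|M|<2N$. ∎

**Theorem 1.** *For every $k\ge2$, every $k$-planar graph has book thickness $O(k\log k)$.*

*Proof.* By Lemmas 2 and 9, the graph has a vertex order whose twists have at most $780(k+1)$ edges. Apply Lemma 1. ∎

Given the drawing, this order can be constructed in polynomial time. For a lower bound, a convex drawing of $K_n$ has fewer than $n^2/4$ crossings per edge, while $K_n$ has book thickness $\lceil n/2\rceil$ for $n\ge4$ [6]. So some $k$-planar graphs need $\Omega(\sqrt k)$ pages.

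## 4 Drawings on surfaces

Now let $G$ be an $(\ell,d)$-shortcut graph over a graph $P$ of Euler genus $g\ge1$. We may assume that $P$ is connected and cellularly embedded. We cut the surface along breadth-first search paths, a standard technique used for instance in [13], and then rearrange the resulting planar order.

Take a breadth-first search tree $T$ with any root. By the tree–cotree decomposition [16], there are $g$ edges outside $T$ whose union with $T$ has an open disk as its complement. Let $Z$ consist of these edges and the paths in $T$ from their ends to the root. The complement of $Z$ is also an open disk, and $Z$ has at most $2g$ vertices at each level.

Cut the surface along $Z$ to obtain a closed disk. Its boundary consists of $2g$ copies of the non-tree edges, separated by walks in $T$ that go first toward the root and then away from it. The boundary vertices are therefore covered by $4g$ paths along which the level is monotone.

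Place a new root outside the disk. Join it to each boundary vertex of old level $i$ by a new path with $i+1$ edges, drawn outside the disk without crossings. Call the resulting plane graph $P'$. In $P'$, each vertex or copy of a vertex of $P$ has its old level plus one. Represent each vertex of $G$ on $Z$ by any one of its copies.

Let $G'$ be the spanning subgraph of $G$ formed by the edges whose routes avoid $Z$. It is an $(\ell,d)$-shortcut graph over $P'$. Apply Section 3 to $G'$ and $P'$, and call the resulting spine order the *planar order*.

Call a core *special* if it contains a boundary vertex of the disk. The core $P'$ is special, and so is the parent of any other special core. A path with monotone levels meets at most one core of each generation, so each generation has at most $4g$ special cores. Assign each vertex of $G$ to the deepest special core among its owner and the ancestors of its owner. The vertices assigned to one special core form a *group*, whose generation is that of the core.

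The *surface order* lists the groups one after another by nondecreasing generation, keeping the planar order within each group.

**Lemma 10.** *The ends of each edge of $G$ lie in groups whose generations differ by at most two.*

*Proof.* For an edge of $G'$, the difference is at most one by Lemma 5. Let $v$ be an end of any other edge, and let its owner have generation $j$. In $P'$, the vertex $v$ is within distance $\ell$ of both its owner and the boundary of the disk. If $j\ge1$, then (1) shows that the parent of the owner is special. So the group of $v$ has generation $j-1$ or $j$. The levels of the two ends differ by at most $\ell$, and by (2) the generations of their owners differ by at most one. ∎

**Lemma 11.** *Every twist of $G$ in the surface order has $O(g\ell(d+1))$ edges.*

*Proof.* Let the ends of the twist be $a_1,\dots,a_m,b_1,\dots,b_m$, in order. Apply Lemma 10 to $a_1b_1$ and $a_mb_m$. Since $a_m$ precedes $b_1$, all ends lie in groups from five consecutive generations, and hence in at most $20g$ groups. As $i$ increases, the groups of $a_i$ and $b_i$ only move forward. So only $O(g)$ different pairs of groups occur.

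Let $t$ be the bound of Lemma 9, and consider the twist edges in $G'$ that belong to one pair of groups. If the groups are equal, these edges form a twist in the planar order, so there are at most $t$ of them. Otherwise one group lies in a block of the planar order that avoids the other group. Divide the edges according to whether their other end precedes or follows this block. Each of the two classes is a twist in the planar order, so there are at most $2t$ edges. In total, the twist contains $O(gt)$ edges of $G'$.

For each end of a remaining twist edge, the generations of its group and its owner differ by at most one, as in the proof of Lemma 10. By (2), the routes of these edges all lie in $O(\ell)$ consecutive levels. Each route contains one of the $O(g\ell)$ vertices of $Z$ at these levels, and each such vertex is on at most $d+1$ of the routes. ∎

**Theorem 2.** *For $g\ge1$ and $k\ge2$, every graph that can be drawn on a surface of Euler genus $g$ with at most $k$ crossings per edge has book thickness $O(gk\log(gk))$.*

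*Proof.* Combine Lemmas 1, 2 and 11, using Lemma 9 in place of Lemma 11 if the graph $P$ is planar. ∎

## 5 Excluded minors

In a tree-decomposition, an *adhesion set* is the intersection of two adjacent bags. The *torso* of a bag is obtained from the subgraph induced by the bag by making each of its adhesion sets a clique.

A graph is *$c$-almost-embeddable* if, after deleting at most $c$ *apex* vertices, it is a union $P_0\cup P_1\cup\dots\cup P_s$ with $s\le c$ and the following properties.

- $P_0$ is embedded in a surface of Euler genus at most $c$. The surface contains disjoint closed disks $D_1,\dots,D_s$ that meet $P_0$ only in vertices on their boundaries.
- The *vortices* $P_1,\dots,P_s$ are pairwise disjoint. The vertices that $P_i$ shares with $P_0$ are those on the boundary of $D_i$.
- If these vertices are $x_1,\dots,x_m$, in order around $D_i$ from a suitable starting point, then $P_i$ has a path-decomposition $W_1,\dots,W_m$ with $x_q\in W_q$ and $|W_q|\le c+1$ for all $q$.

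**Lemma 12 (Robertson and Seymour [22]; see also [10, Chapter 12]).** *For every graph $H$ there is a $c$ such that every graph with no $H$-minor has a tree-decomposition whose torsos are $c$-almost-embeddable.*

We first treat a single torso. The vortices will be placed next to the root, where our spine order is simply the preorder.

**Lemma 13.** *For all $c,\ell,d$ there is a $t$ such that every $(\ell,d)$-shortcut graph $G$ over a $c$-almost-embeddable graph has a vertex order whose twists have at most $t$ edges.*

*Proof.* We may assume that $\ell\ge4$. At most $c(d+1)$ edges of any twist have routes containing an apex. So we may discard all edges with such routes and place the apex vertices anywhere.

Extend $P_0$ to a graph $P$ as follows. For each vortex $P_i$, with the notation above, add the path $x_1\dots x_m$ along the boundary of $D_i$. Add a vertex $r_i$ inside $D_i$, adjacent to every $x_q$. For a vertex $w$ of the vortex, the set $I(w)=\{x_q:w\in W_q\}$ forms a subpath of $x_1\dots x_m$. If $w$ is not in $P_0$, attach it as a leaf to the first vertex of $I(w)$. Finally, add a root adjacent to every $r_i$ and to one vertex of each remaining component. The graph $P$ is connected and has Euler genus at most $3c$.

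The edges of $G$ whose routes contain no vortex vertex form an $(\ell,d)$-shortcut graph over $P$. Order the vertices by applying Section 4 to this graph, with the root just added. If $P$ is planar, use Section 3 and set $P'=P$ and $Z=\emptyset$. By Lemmas 9 and 11, twists among these edges have bounded size. It remains to bound a twist $M$ all of whose routes meet vortices.

For $e\in M$, let $B_e$ be the union of the vertex set of $Q_e$ and the sets $I(w)$ for the vortex vertices $w$ on $Q_e$. This set is connected in $P$, because adjacent vertices of a vortex share a bag. Each vertex of $P$ is in at most $(c+1)(d+1)$ of these sets. All of the sets lie at levels at most $\ell+2$ in $P$. Since $Z$ has boundedly many vertices at these levels, we may discard boundedly many edges of $M$ and assume that each $B_e$ avoids $Z$. Each $B_e$ is then connected in $P'$.

In $P'$, the ends of edges of $M$ have level at most $\ell+3<2\ell$. By (2), they are all owned by the core of generation $0$. They therefore appear on the spine in the preorder of $P'$.

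Let $\Gamma_e$ consist of the vertices of $Q_e$, the first vertex of each $I(w)$ used in $B_e$, and the ancestors in $P'$ of the ends of $e$. Then $|\Gamma_e|=O(\ell)$. When two subpaths of a path intersect, one contains the first vertex of the other. So if $\Gamma_e\cap B_f$ and $\Gamma_f\cap B_e$ were both empty, then $B_e$ and $B_f$ would be disjoint, and Lemma 3 would show that $e$ and $f$ do not interleave.

Thus, for every two edges of $M$, one of these two intersections is nonempty. Each $\Gamma_e$ meets $O(\ell(c+1)(d+1))$ of the sets $B_f$. Counting pairs as in Lemma 9 bounds $|M|$. ∎

**Theorem 3.** *There is a function $F$ such that every $(\ell,d)$-shortcut graph over a graph with no $H$-minor has book thickness at most $F(H,\ell,d)$.*

*Proof.* Let $G$ be such a shortcut graph over $P$. By adding isolated vertices, assume that $V(G)=V(P)$. Take a rooted tree-decomposition from Lemma 12, with nonempty bags $X_s$, and let $t$ be the bound of Lemma 13. For a node $s$, let $A_s$ be its adhesion set with its parent, or the empty set if $s$ is the root. Let $V_s$ be the set of vertices that occur only in bags of the subtree at $s$. Every path from $V_s$ to a vertex outside $V_s$ meets $A_s$.

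Each torso is an $(\ell,d)$-shortcut graph over itself. By Lemmas 1 and 13 it is a union of boundedly many outerplanar graphs, so it has bounded degeneracy. Orient each torso acyclically with outdegree at most a constant $\delta$. Every nonempty clique then has a vertex with edges directed to all its other vertices. For each child $r$ of $s$, let $z_r$ be this vertex of $A_r$ in the torso at $s$. If $A_r$ is empty, let $z_r$ be any vertex of $X_s$. Put $m=(\delta+1)(d+1)$.

Define $\rho_s:V_s\to X_s$ by setting $\rho_s(v)=v$ for $v\in X_s$, and $\rho_s(v)=z_r$ when $v\in V_r$ for a child $r$. Form a graph $G_s$ on $X_s$ by joining $\rho_s(u)$ to $\rho_s(v)$ whenever they are distinct and $uv$ is an edge of $G$ inside $V_s$.

To route this edge, list $\rho_s(u)$, then the vertices of $Q_{uv}$ in $X_s$ in order, and then $\rho_s(v)$. Consecutive entries are equal or adjacent in the torso. So the list contains a path from $\rho_s(u)$ to $\rho_s(v)$ whose internal vertices are internal vertices of $Q_{uv}$. Thus $G_s$ is an $(\ell,d)$-shortcut graph over the torso, and $X_s$ has an order in which twists of $G_s$ have at most $t$ edges.

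We order $V_s$ recursively. List the fibers $\rho_s^{-1}(z)$ according to the order of $X_s$. Within the fiber of $z$, put $z$ first if it belongs to $V_s$, followed by the recursively ordered sets $V_r$ with $z_r=z$. At the root we obtain an order of $V(G)$ in which every $V_s$ is an interval.

Consider a twist in this order. Choose a deepest node $s$ such that $V_s$ contains both ends of some twist edge. Then every twist edge has an end in $V_s$. If its other end is outside $V_s$, its route meets $A_s$. Since $|A_s|\le\delta+1$, there are at most $m$ such edges.

Let the other twist edges be $a_1b_1,\dots,a_nb_n$, numbered in order. None has both ends in the set $V_r$ of one child. So if one of them has an end in the fiber of $z$, its route contains $z$ or an outneighbor of $z$ in the torso. Each fiber therefore contains ends of at most $m$ of these edges.

Select the edges with indices $1,m+1,2m+1,\dots$ and discard the last one selected. All ends of the remaining selected edges lie in different fibers, so their images under $\rho_s$ form a twist of $G_s$. Hence $\lceil n/m\rceil-1\le t$, and the original twist has at most $m(t+2)$ edges. Lemma 1 completes the proof. ∎

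For example, if $P$ has maximum degree $\Delta\ge2$, then shortest paths make the $r$th power of $P$ an $(r,\Delta^{2r})$-shortcut graph over $P$. When $P$ has no $H$-minor, the book thickness of this power is therefore bounded in terms of $H$, $\Delta$ and $r$. Some restriction on $P$ beyond bounded degree is needed. Strong products of three paths have bounded degree and unbounded book thickness [15].

## 6 Conclusion

We have shown that a bounded number of crossings per edge can always be exchanged for a bounded number of pages, in the plane and on every fixed surface. The largest book thickness of a $k$-planar graph lies between $\Omega(\sqrt k)$ and $O(k\log k)$. What is its true growth rate? The logarithmic factor comes only from coloring a general circle graph, so a direct page assignment for our spine order might remove it.

Our counting argument needs each lead to pass only through vertices used by few routes. It does not apply when an edge may cross arbitrarily many edges with a common endpoint. We do not know whether fan-planar graphs have bounded book thickness.
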